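# Failure of the hyperkähler Arnold conjecture for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the target is a closed flat hyperkähler manifold, the Hamiltonian-perturbed Fueter equation on a flat 3-torus always has a contractible solution. We prove that this is false for K3 surfaces. For every Kummer metric close enough to the orbifold limit and every flat 3-torus, there is a nonempty open set of Hamiltonians with no contractible Fueter map. Consequently the count of contractible solutions is not a deformation invariant, and loss of compactness cannot be avoided in one-parameter families. The proof forces every null-homologous solution to contain a thin, twisted tube of holomorphic spheres.

## 1 Introduction

Let $M=\mathbb R^3/\Lambda$ be a flat torus and let $(X,g_X,I_1,I_2,I_3)$ be a closed hyperkähler manifold with Kähler forms $\omega_a=g_X(I_a\cdot,\cdot)$. Given $H\in\mathcal P:=C^\infty(M\times X,\mathbb R)$, an **$H$-Fueter map** is a smooth solution $f:M\to X$ of
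$$\mathcal Ff:=\sum_{a=1}^3I_a\partial_af=\nabla H(f),\tag{1.1}$$
where the gradient is taken along $X$. Since $\Lambda$ is arbitrary, this covers all constant frames on $T^3$. We call $f$ **null-homologous** if $f^*$ vanishes on $H^2(X,\mathbb R)$. The identity
$$|df|^2\,\mathrm{vol}=|\mathcal Ff|^2\,\mathrm{vol}-2\sum_a dx_a\wedge f^*\omega_a\tag{1.2}$$
from [HNS09] gives $\|df\|_{L^2}=\|\mathcal Ff\|_{L^2}$ for such maps. Null-homologous solutions therefore have a priori bounded energy.

Equation (1.1) is the quaternionic analogue of Hamilton's equation for periodic orbits. The corresponding Arnold conjecture predicts a contractible solution for every $H$, and at least $\sum_ib_i(X)$ of them if all are nondegenerate. The following is known.

- For flat $X$ the prediction holds. Hohloch–Noetzel–Salamon [HNS09] proved it by constructing a Floer homology. Ginzburg–Hein [GH12] added the cup-length bound, and Salamon [Sal13] treated more general frames. These works led to the expectation of a richer theory for non-flat targets, above all K3 surfaces.
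- For general $X$, a sequence of bounded energy subconverges away from a bubbling locus and a set of non-removable singularities, by Walpuski [Wal17] and Bellettini–Tian [BT19]. Stronger results for targets without rational curves appear in [Esf23, AB26]. Walpuski asks whether generic data behave well enough for solutions to be counted.
- Rzemieniecki [Rze26] showed that bubbling has infinite codimension in $\mathcal P$, provided that the limit is smooth and the bubbles attach to it.

Our main result shows that the prediction fails for K3 surfaces, and does so stably. Its hypothesis (Definition 2.1) holds for all Kummer metrics whose exceptional curves are sufficiently small.

**Theorem 1.1.** *There is a constant $\varrho_*$ with the following property. Let $X$ be a hyperkähler K3 surface with an Eguchi–Hanson region of size $\varrho_*$, and let $\Sigma$ be the central sphere of that region. For every flat 3-torus $M$ there is a nonempty open set $\mathcal U\subset\mathcal P$ such that, for $H\in\mathcal U$, every null-homologous $H$-Fueter map is homotopic to a composition*
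$$M\xrightarrow{\ \deg\pm1\ }S^3\xrightarrow{\ \mathrm{Hopf}\ }\Sigma\subset X.\tag{1.3}$$
*In particular, no $H\in\mathcal U$ admits a contractible Fueter map.*

Taking products gives counterexamples in every dimension $4n\ge 4$. Small Morse Hamiltonians have a signed count of $\chi(X)=24$ contractible solutions, so this count is not invariant. Thus there is no Floer homology generated by smooth contractible solutions which is isomorphic to $H_*(X)$ for generic $H$.

Let $\mathcal P^{\rm nc}$ be the set of $H$ for which there exist $H_i\to H$ and contractible $H_i$-Fueter maps $f_i$ with $\|df_i\|_{L^\infty}\to\infty$.

**Corollary 1.2.** *In the situation of Theorem 1.1, every continuous path in $\mathcal P$ from $0$ to $\mathcal U$ meets $\mathcal P^{\rm nc}$.*

So, in contrast with the bubbling studied in [Rze26], loss of compactness in general does not even have codimension two.

The idea of the proof is as follows. Near $\Sigma$ the target looks like $T^*\mathbb P^1$. Split $\mathbb R^3=\mathbb R\times\mathbb C$ with coordinates $(t,z)$. For Hamiltonians built from the moment map of $\mathrm{SL}_2(\mathbb C)$, solutions independent of $t$ determine holomorphic line subbundles of a rank two bundle. We use bundles which are trivial for $\tau\ne0$ and jump to $\mathcal O(1)\oplus\mathcal O(-1)$ at $\tau=0$. For small $\tau$, the planar solution with a prescribed value at infinity contains the thin bubble $z\mapsto[z:-\tau]$.

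We let $\tau(t)$ run once around a small circle. The loop is slow enough that the phase of the bubble must follow it, and fast enough that the position of the bubble cannot react. Every solution then contains a tube with one full twist. A second, much smaller Hamiltonian prescribes the value at infinity.

Section 2 reduces Theorem 1.1 to three statements, Theorems A, B and C. The remaining sections prove them.

**Remark 1.3.** The theorem concerns flat tori and K3 metrics near an orbifold limit. It does not treat Cartan hypercontact domains such as $S^3$, for which [HNS09] formulate their conjectural theory. It also leaves open whether a count that combines different homotopy classes, or includes singular solutions, can be invariant.

**Remark 1.4.** Reductions of related gauge-theoretic equations to holomorphic data on two-dimensional slices appear in [Doa19, Wil26]. Section 4 uses decay iterations familiar from harmonic map theory, as in [CWY99], and Section 5 uses the classical similarity principle. Proposition 4.2 is a quantitative local version, for the sphere $\Sigma$, of the attachment property assumed in [Rze26].

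## 2 Proof of the main theorem

Realize $Y=T^*\mathbb P^1$ as the space of pairs $(\alpha,\mu)$, where $\alpha\subset\mathbb C^2$ is a line and $\mu\in\alpha^{\otimes2}\subset\mathrm{Sym}^2\mathbb C^2$. Give $Y$ the Eguchi–Hanson structure, with $I_1$ the usual complex structure and $\Omega=\omega_2+i\omega_3$ a multiple of the canonical symplectic form. Put
$$\Sigma=\{\mu=0\},\qquad\rho=(1+|\mu|^2)^{1/4},\qquad Y_\varrho=\{\rho<\varrho\}.$$

**Definition 2.1.** $X$ has an **Eguchi–Hanson region of size $\varrho$** if, after scaling $g_X$ and rotating $(I_1,I_2,I_3)$, there is an open embedding $Y_\varrho\to X$ which preserves $I_1$ and $\Omega$ and under which $\|g_X-g_Y\|_{C^2}\le\varrho^{-2}$.

The gluing construction of Kummer metrics [Don12] provides such regions of any size; see also [Lye22]. It keeps the complex structure fixed, and the rescaled metrics converge smoothly to $g_Y$ on compact subsets of $Y$ as the exceptional curves shrink. The normalizing factor of $\Omega$ tends to $1$ and is absorbed by dilating the fibres of $Y$.

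We write $\operatorname{avg}_B$ for the mean over $B$.

**Definition 2.2.** Let $H_0\in C_c^\infty(\mathbb R^3\times X)$, $y_0\in X$ and $\delta>0$. A null-homologous smooth map $f:M\to X$ is a **$\delta$-solution** if there is an $r_0\ge1/\delta$ such that balls of radius $r_0$ embed in $M$, $H_0$ is supported over $B_{r_0}(0)$, and

1. $\mathcal Ff-\nabla H_0(f)$ has norm at most $\delta$ in $L^2$ and in $L^\infty$;
2. $\operatorname{avg}_{B_{r_0}(x)}\operatorname{dist}(f,y_0)\le\delta$ for all $x\in M$.

The first ingredient localizes the problem.

**Theorem A.** *Let $X$ be closed and connected, and fix $\Lambda,H_0,y_0,\delta$. For all large $\lambda$ there is a nonempty open set of Hamiltonians on $(\mathbb R^3/\lambda\Lambda)\times X$ all of whose null-homologous Fueter maps are $\delta$-solutions.*

The second is the heart of the paper.

**Theorem B.** *There is a $\varrho_*$ such that, if $X$ has an Eguchi–Hanson region of size $\varrho_*$, then there exist $H_0,y_0,\delta$ for which every $\delta$-solution, on any flat torus, is homotopic to a map (1.3).*

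The third is topological.

**Theorem C.** *If $X$ is a K3 surface, the maps (1.3) are not contractible.*

*Proof of Theorem 1.1.* Scaling $g_X$ only rescales $H$. A rotation of $(I_1,I_2,I_3)$ is compensated by a rotation of $\Lambda$. Take $H_0,y_0,\delta$ from Theorem B and apply Theorem A. If $f$ is an $H$-Fueter map on $\mathbb R^3/\lambda\Lambda$, then $f(\lambda\,\cdot)$ is a Fueter map on $M$ for $\lambda H(\lambda\,\cdot,\cdot)$, and conversely. This gives $\mathcal U$. The last assertion follows from Theorem C. ∎

## 3 Localization and topology

*Proof of Theorem A.* Choose a Morse function $h$ on $X$. After composing with a diffeomorphism, all its critical points lie within $\delta/4$ of $y_0$. Consider the Hamiltonians
$$H=H_0+\lambda^{-7/4}h+H',\qquad\sup|\nabla H'|<\lambda^{-2}.$$
Let $f$ be a null-homologous solution. The constants below are independent of $\lambda$ and $f$.

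The error in Definition 2.2(1) is $O(\lambda^{-7/4})$ in $L^\infty$ and $O(\lambda^{-1/4})$ in $L^2$. Hence $\|df\|_{L^2}\le C$. By the Poincaré inequality there is a $y\in X$ with $\|\operatorname{dist}(f,y)\|_{L^2}\le C\lambda$.

Let $\Phi:X\to T_yX$ be a cut-off normal chart at $y$. Then
$$\sum_aI_a(y)\,\partial_a(\Phi\circ f)=d\Phi(\nabla H)+O\big(|df|\operatorname{dist}(f,y)\big).$$
The left side has integral zero. Therefore
$$\lambda^{5/4}|\nabla h(y)|\le C(1+\lambda^{3/4}+\lambda).$$
For large $\lambda$ this forces $\operatorname{dist}(y,y_0)\le\delta/2$. Condition (2) follows with $r_0$ a small multiple of $\lambda$. ∎

*Proof of Theorem C.* The intersection form of $X$ is indefinite, so isotropic classes span $H^2(X,\mathbb R)$. As $[\Sigma]\ne0$, there are a closed 2-form $\kappa$ and a 3-form $\nu$ with $\int_\Sigma\kappa\ne0$ and $d\nu=\kappa\wedge\kappa$.

For null-homologous $f$, write $f^*\kappa=da$. By Stokes' theorem, $\int_M(a\wedge da-f^*\nu)$ depends only on the homotopy class of $f$. It vanishes for constant maps and equals $\pm(\int_\Sigma\kappa)^2$ for (1.3). ∎

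*Proof of Corollary 1.2.* The set $\mathcal P^{\rm nc}$ is closed. Over its complement, the space of contractible solutions is proper by elliptic regularity. Suppose that a path from $0$ to $\mathcal U$ avoids $\mathcal P^{\rm nc}$.

For $H=0$ the contractible solutions are the constants, and the kernel of the linearization consists of constants. By properness and the implicit function theorem, the contractible solutions for a small multiple of a Morse function $h$ are exactly the critical points of $h$, and they are nondegenerate.

Perturb the path so that it starts at this Hamiltonian and is transverse; see [HNS09, Theorem 4.1] and [Rze26, §4]. The solutions along it form a compact 1-manifold whose boundary is $\operatorname{Crit}(h)$. Each arc has both ends over the initial point of the path, so the spectral flow of the linearization along it is odd.

Close up an arc by a path of constant maps, obtaining $F:T^4\to X$. The spectral flow around this loop is the index of a Dirac operator on the quaternionic line bundle $F^*TX$. Since $b_2(T^4)<b_2(X)$, the map $F$ has degree zero. Hence the bundle is trivial and the index vanishes. The two ends of each arc therefore have Morse indices of opposite parity. This contradicts $\chi(X)=24$. ∎

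## 4 Two regularity estimates

From now on $X$ has an Eguchi–Hanson region $Y_\varrho$ with $\varrho$ large, and $y_0$ is the point with $\mu=e_1^2$. For a map into $Y_\varrho$ we also write $\alpha,\mu,\rho$ for the compositions. The symbols $\lesssim$ and $\approx$ hide universal constants.

The Eguchi–Hanson metric is asymptotic to $\mathbb C^2/\pm1$, and
$$|v|^2\approx\rho^2|d\alpha(v)|^2+\rho^{-2}|d\mu(v)|^2,\qquad|d\rho|\lesssim1.\tag{4.1}$$
Call $y$ **$d$-regular** if on $B_d(y)$ the curvature is bounded by $d^{-2}$ and the injectivity radius is at least $d$. Points with $\rho\le\varrho/2$ are $c\rho$-regular and satisfy $\rho\approx1+\operatorname{dist}(\cdot,y_0)$.

Put $t=x_1$, $z=x_2-ix_3$ and $\bar\partial f=\frac12(\partial_2f-I_1\partial_3f)$. Then
$$\mathcal Ff=I_1\partial_tf+2I_2\bar\partial f,\qquad|\mathcal Ff|^2=|\partial_tf|^2+4|\bar\partial f|^2+4\operatorname{Im}f^*\Omega(\partial_t,\partial_{\bar z}).\tag{4.2}$$

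Let $J\psi=|x|^{-2}*\psi$ and $\mathcal D_y=\sum_a I_a(y)\partial_a$. Using the fundamental solution of $\mathcal D_y$, any $v:B\to T_yX$ on a ball splits as
$$v=v_0+v_1,\qquad v_0\text{ harmonic},\qquad|v_1|\lesssim J(1_B|\mathcal D_yv|).\tag{4.3}$$

We also need the Fefferman–Phong inequality in the form of [CF90]. If $\int_{B_\sigma}V^2\le\Theta^2\sigma$ for all balls $B_\sigma\subset\mathbb R^3$, then $\|Vu\|_{L^{3/2}}\lesssim\Theta\|du\|_{L^{3/2}}$ for $u\in C_c^\infty$. By the boundedness of the Riesz transforms and duality,
$$\|J(V\psi)\|_{L^3}\lesssim\Theta\|\psi\|_{L^3}.\tag{4.4}$$

**Proposition 4.1.** *Let $f:B_s\to X$ be smooth, and put $\Gamma=\sup|\mathcal Ff|$ and $\Theta^2=s^{-1}\int_{B_s}|df|^2+s^2\Gamma^2$. There is a universal $c>0$ such that, if $\Theta+\operatorname{avg}_{B_s}\operatorname{dist}(f,y_0)\le c\varrho$, then $f(B_{s/2})$ lies in $Y_{\varrho/2}$ and has diameter $\lesssim\Theta$.*

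*Proof.* By (1.2), Stokes' theorem and Wirtinger's inequality,
$$\int_{B_\sigma}|df|^2\le C\Gamma^2\sigma^3+\sigma\int_{\partial B_\sigma}|df|^2$$
on every ball in $B_s$. The resulting monotonicity shows that (4.4) applies to $V=1_{B_{3s/4}}|df|$.

The Poincaré inequality gives a point $\bar y$ with $\operatorname{avg}_{B_s}\operatorname{dist}(f,\bar y)\lesssim\Theta$. Put $d=\Theta/\epsilon_0$, where $\epsilon_0$ is a small universal constant. We claim that every $d$-regular value $f(x)$ with $x\in B_{s/2}$ lies within $C\Theta$ of $\bar y$.

Write $d_y=\min\{\operatorname{dist}(f,y),d\}$. For $\sigma\le s/4$ let
$$W(\sigma)=\min_y\big(\operatorname{avg}_{B_\sigma(x)}d_y^3\big)^{1/3},$$
and let $y_\sigma$ be a minimizer. The Sobolev–Poincaré inequality gives $W\lesssim\Theta$.

Suppose that $y=y_\sigma$ is within $d/4$ of $f(x)$. Let $v$ be the composition of $f$ with $\exp_y^{-1}$, cut off between the radii $d/4$ and $d/2$. Let $q=\min\{(\operatorname{dist}(f,y)-d/8)_+,d/8\}$. Then
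$$|\mathcal D_yv|\lesssim\Gamma+|df|\,d_y/d,\qquad|dq|\lesssim|df|\,d_y/d.$$
The function $q$ vanishes on half of $B_\sigma(x)$, so $q\lesssim J(1_{B_\sigma(x)}|dq|)$ there. By (4.3) and (4.4), the $L^3$-means of $v_1$ and $q$ are $\lesssim\epsilon_0W(\sigma)+\sigma\Gamma$. For $y'=\exp_yv_0(x)$ we have $d_{y'}\lesssim|v-v_0(x)|+q$. Hence, for small $\theta$,
$$W(\theta\sigma)\le C\theta W(\sigma)+C\theta^{-1}\big(\epsilon_0W(\sigma)+\sigma\Gamma\big).$$
Fix $\theta$ and then $\epsilon_0$ so that this is at most $\frac12W(\sigma)+C\sigma\Gamma$.

Let $\sigma_j=\theta^js/4$. Then $y_{\sigma_j}\to f(x)$, and consecutive centres are at distance $\lesssim W(\sigma_j)+W(\sigma_{j+1})$. Let $j_0$ be the least index from which on all centres are within $d/4$ of $f(x)$. The decay estimate gives $\sum_{j\ge j_0}W(\sigma_j)\lesssim\Theta$. Thus $y_{\sigma_{j_0}}$ is within $C\Theta$ of $f(x)$, and so is its predecessor if $j_0>0$. For small $\epsilon_0$, minimality forces $j_0=0$. The claim follows.

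Points with $\rho=\varrho/2$ are $d$-regular and far from $\bar y$, so they are not attained on $B_{s/2}$. By connectedness, $f(B_{s/2})\subset Y_{\varrho/2}$. The points of $Y_{\varrho/2}$ which are not $d$-regular form a set of diameter $\lesssim\Theta$. So the connected set $f(B_{s/2})$ is covered by two sets of diameter $\lesssim\Theta$. ∎

The next estimate excludes necks between a solution and a bubble on $\Sigma$. It requires no smallness of the energy.

**Proposition 4.2.** *There is a universal $n$ with the following property. Let $1/\varrho<d<1/2$. Let $f:B_s(x)\to\{\rho\le1/d\}$ be smooth, and let $y\in\{\rho\le1/d\}$ satisfy $|\mu(y)|\ge d$. If*
$$W:=\big(\operatorname{avg}_{B_s(x)}|\mu\circ f-\mu(y)|^2\big)^{1/2}+\big(s\sup|\mathcal Ff|\big)^{1/2}\le d^n,$$
*then $|\mu(f(x))-\mu(y)|\le W^{1/2}$.*

*Proof.* Let $C_d$ denote a fixed power of $1/d$, and put $w=\mu\circ f-\mu(y)$. We use only $|\mu(y)|\ge d/2$. Then $d\mu_y$ has a complex linear left inverse $\Pi$ with $|\Pi|\le C_d$, and $\operatorname{dist}(f,y)\le C_d|w|$.

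Subtract from the Liouville form the differential of a suitable linear function of $\mu$. This gives a holomorphic 1-form $\lambda$ with $d\lambda=\Omega$, $\lambda_y=0$ and $|\lambda\circ f|\le C_d|w|$. Now
$$f^*\Omega(\partial_t,\partial_{\bar z})=\partial_t\big(\lambda(\bar\partial f)\big)-\partial_{\bar z}\big(\lambda(\partial_tf)\big).$$
Multiplying (4.2) by the square of a cut-off function and integrating by parts yields
$$s^{-1}\int_{B_{3s/4}}|\partial_tf|^2+|\bar\partial f|^2\le C_dW^2.$$
Since $\mu$ is holomorphic, the same bound holds for $\partial_tw$ and $\bar\partial w$. The $L^2$-estimate for $\bar\partial$ in each plane gives $s^{-1}\int_{B_{s/2}}|dw|^2\le C_dW^2$. Hence the $L^6$-mean of $w$ on $B_{s/2}$ is at most $C_dW$.

Put $v=\Pi w$. The map $\Pi\circ\mu$ is $I_1$-holomorphic and its differential at $y$ is the identity. Therefore
$$|\mathcal D_yv|\le C_d\big(|\mathcal Ff|+|w||\bar\partial f|\big),\qquad|w-d\mu_yv|\le C_d|w|^2.$$
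Apply (4.3) on $B_{s/2}$. As $J:L^{6/5}\to L^2$ is bounded, the $L^2$-mean of $v_1$ is at most $C_dW^2$. So on $B_{\theta s}$ the function $w$ differs from a constant by at most $C_d(\theta W+\theta^{-3/2}W^2)$ in $L^2$-mean.

Choose a value $y'$ of $f$ on $B_{\theta s}$ for which $\mu(y')-\mu(y)$ is at least this close to that constant. The quantity $W'$ associated with $B_{\theta s}$ and $y'$ satisfies
$$W'\le C_d(\theta^{1/2}W+\theta^{-3/2}W^2).$$
Take $\theta$ to be a large power of $d$, and then take $n$ large. This gives $W'\le W/2$ and $|\mu(y')-\mu(y)|\le C_dW$. The argument can be iterated, since all centres retain $|\mu|\ge d/2$. In the limit, $|\mu(f(x))-\mu(y)|\le C_dW\le W^{1/2}$. ∎

## 5 Almost holomorphic slices

Fix $\gamma=\min\{1/100,\,1/(15n)\}$. For a small parameter $\epsilon$, put
$$\ell=\epsilon^{\gamma-1},\qquad L=\epsilon^{-10},\qquad R=\epsilon^{-210}.$$
We write $a\lessapprox b$ if, for every $\kappa>0$, one has $a\le\epsilon^{-\kappa}b$ once $\epsilon$ is small enough. The threshold must be independent of $X$, $M$ and the maps considered. The notation $o(1)$ is uniform in the same sense.

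Let $D_s$ denote discs in $\mathbb C$, and let $\mathcal CF=(\pi z)^{-1}*F$ be the Cauchy transform. Let $\omega$ be the Fubini–Study form of area $\pi$. A **bump of radius $s$** is a function $\phi$ which equals $1$ on a disc of radius $s$, is supported in the doubled disc, and satisfies $|\nabla^j\phi|\lesssim s^{-j}$ for $j\le2$.

### 5.1 A jumping family

Choose a smooth $k:\mathbb C\to\mathrm{SL}_2(\mathbb C)$ with $k=1$ on $D_{1/2}$ and $k=\operatorname{diag}(1/z,z)$ for $|z|\ge1$. This is possible because $\mathrm{SL}_2(\mathbb C)$ is simply connected. Choose a smooth $\chi$ with $\chi=0$ on $D_{1/2}$ and $\chi=1$ for $|z|\ge1$. For $0<|\tau|\le1$ define
$$k_\tau=k\begin{pmatrix}1&0\\ \tau\chi/z&1\end{pmatrix},\qquad G_\tau=k_\tau\begin{pmatrix}z&1/\tau\\-\tau&0\end{pmatrix}.$$
For $|z|\ge1$ these are
$$k_\tau=\begin{pmatrix}1/z&0\\ \tau&z\end{pmatrix},\qquad G_\tau=\begin{pmatrix}1&1/(\tau z)\\0&1\end{pmatrix}.$$
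Write $b_G=(\bar\partial G)G^{-1}$. Then
$$b_{G_\tau}=(\bar\partial k)k^{-1}+\tau\beta,\qquad\beta=k\begin{pmatrix}0&0\\ \bar\partial\chi/z&0\end{pmatrix}k^{-1}.$$

Since $\pi_2(\mathrm{SL}_2(\mathbb C))=0$, there is a smooth path $G^s$, $0\le s\le\frac12$, from the identity to $G_1$ through maps which outside $D_1$ have the form $\left(\begin{smallmatrix}1&c/z\\0&1\end{smallmatrix}\right)$. Fix it once and for all, and assign the value $\tau=1$ to its members. Continue it smoothly for $\frac12\le s\le1$ by $G_\tau$, with $\tau$ decreasing from $1$ to $\epsilon$. We arrange $|\partial_sb_{G^s}|\lesssim1$.

Let $\mathcal G$ consist of the $G^s$ and of the $G_\tau$ with $|\tau|=\epsilon$. For $G\in\mathcal G$ put
$$A=\operatorname{diag}(\tau,1)G^{-1},\qquad\mu_G=(Ge_1)^2,\qquad\Psi_{G,p}=G\binom1{-\tau p}.$$
The function $b_G$ is uniformly bounded and supported in $\bar D_1$. The function $\mu_G$ is uniformly bounded and equals $e_1^2$ outside $D_1$. For $G=G_\tau$,
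$$A=\begin{pmatrix}0&-1\\ \tau&z\end{pmatrix}k_\tau^{-1},\qquad A\big|_{|z|\ge1}=\begin{pmatrix}\tau&-1/z\\0&1\end{pmatrix},\qquad\Psi_{G,p}=k_\tau\binom{z-p}{-\tau}.\tag{5.1}$$
So $|A|\lesssim1$ and $|A^{-1}|\lesssim1/|\tau|$ for all $G\in\mathcal G$.

The group $\mathrm{SL}_2(\mathbb C)$ acts on $Y$ preserving $\Omega$, with moment map $\mu$. Explicitly, define $\langle b,\Psi^2\rangle=c_0\det(\Psi,b\Psi)$. For the appropriate constant $c_0$,
$$\nabla\operatorname{Re}\langle b,\mu\rangle=2I_2(b\cdot y),\tag{5.2}$$
where $b\cdot y$ is the infinitesimal action. This identity depends only on $\Omega$, so it also holds for $g_X$. Finally,
$$\int_{\mathbb C}\langle\partial_sb_{G^s},\mu_{G^s}\rangle=\int_{\mathbb C}\partial_{\bar z}\big\langle(G^s)^{-1}\partial_sG^s,e_1^2\big\rangle=0,\tag{5.3}$$
because the function being differentiated vanishes outside $D_1$.

### 5.2 Estimates for slices

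A **slice** is a smooth map $u:\bar D_{2R}\to Y_\varrho$ together with an element $G\in\mathcal G$. Let $\eta$ be a number such that $\xi=\bar\partial u-b_G\cdot u$ satisfies $\|\xi\|_{L^2}\lesssim\eta$. The slice is **framed** if $u=y_0$ near the boundary and the induced map $S^2\to Y$ is null-homotopic. We extend framed slices to $\mathbb C$ by $y_0$.

Let $\hat\alpha$ be a unit vector spanning $\alpha$. Put
$$m=|A\hat\alpha|,\qquad d\nu=(1+|z|)^{-2}\,d\mathrm{area},\qquad\mathsf m^2=\int_{D_{2R}}m^4\,d\nu.$$
Note that $\mathsf m\lessapprox1$.

**Proposition 5.1.** *Let $\delta_u=\sup_{R\le|z|\le2R}|\mu-e_1^2|$, or $\delta_u=0$ if the slice is framed. Then*
$$|\tau|^2\|\mu-\mu_G\|_{L^1(D_1)}\lesssim\|A(\mu-\mu_G)\|_{L^1(D_1)}\lessapprox\delta_u+\eta(\eta+|\tau|+\mathsf m).$$

*Proof.* Here $A$ acts on $\mathrm{Sym}^2\mathbb C^2$. The first inequality follows from $|A^{-1}|\lesssim1/|\tau|$.

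Put $w=A(\mu-\mu_G)=A\mu-\tau^2e_1^2$. By equivariance, $\bar\partial w=A\,d\mu(\xi)$. Differentiating $\mu=\sigma\hat\alpha^2$ and using (4.1) gives
$$|A\,d\mu(\xi)|\lesssim\big(\rho m^2+|\mu|m/\rho\big)|\xi|\lesssim\big(m^2+|A\mu|^{1/2}\big)|\xi|.$$
Hence $|\bar\partial w|\lesssim(m^2+|\tau|+|w|^{1/2})|\xi|$.

Apply Cauchy's formula to $w$, cut off on $R\le|z|\le2R$. No cut-off is needed in the framed case. Since $\int_{D_{2R}}|z-z'|^{-1}d\nu(z)\lesssim(1+|z'|)^{-1}\log R$, the Cauchy–Schwarz inequality gives
$$\int|w|\,d\nu\lessapprox\delta_u+\eta\Big(\mathsf m+|\tau|+\Big(\int|w|\,d\nu\Big)^{1/2}\Big).$$
Absorb the last term. ∎

**Proposition 5.2.** *Suppose that the slice is framed and $\eta\le\epsilon^{\gamma/3}$. Then $\mathsf m\lessapprox\eta+|\tau|$, and hence*
$$\|\mu-\mu_G\|_{L^1(D_1)}\lessapprox\eta/|\tau|+\eta^2/|\tau|^2.\tag{5.4}$$
*If $\eta\le\epsilon^{1+\gamma/8}$, there is a $p\in\mathbb C$ with $|p|\lessapprox\eta/|\tau|$ such that, for $\epsilon^2\le s\le1$:*

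1. *$\operatorname{avg}_D\operatorname{dist}(\alpha,[\Psi_{G,p}])\lessapprox\eta/|\tau|$ for every disc $D$ of radius $s$;*
2. *$\big|\int\phi\,(\alpha^*\omega-[\Psi_{G,p}]^*\omega)\big|\lessapprox\eta/|\tau|+s$ for every bump $\phi$ of radius $s$;*
3. *if $|\tau|=\epsilon$, then $\operatorname{avg}_{D_{\epsilon^2}(p)}|\hat\alpha_1|^2\lessapprox\epsilon^2$.*

*Proof.* **Step 1: linearization.** Choose a smooth traceless matrix function $\Xi$, supported in $D_{2R}$, with $\bar\partial\alpha=(b_G+\Xi)\cdot\alpha$ and $\|\Xi\|_{L^2}\lesssim\eta$. Since $\alpha$ has degree zero, it has a nowhere vanishing lift to $\mathbb C^2$ which equals $e_1$ near infinity. After multiplying by the exponential of a scalar Cauchy transform, we obtain a nowhere vanishing lift $\tilde\alpha$ with
$$\bar\partial\tilde\alpha=(b_G+\Xi)\tilde\alpha,\qquad\tilde\alpha(\infty)=e_1.$$

Let $\Xi'$ be any bounded traceless matrix function supported in $D_{2R}$ with $\|\Xi'\|_{L^2}\lesssim\eta$. For $2<j<\infty$, the Hardy–Littlewood–Sobolev inequality gives
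$$\|\mathcal C(\Xi'S)\|_{L^j(\mathbb C)}\le C_j\eta\|S\|_{L^j(D_{2R})}.$$
So $S=1+\mathcal C(\Xi'S)$ has a unique solution, and $\|S-1\|_{L^j}\le C_j\eta R^{2/j}$. It satisfies $\bar\partial S=\Xi'S$ and $S(\infty)=1$. Its determinant is holomorphic and hence equal to $1$. Taking $j$ large shows that, for each fixed $i$,
$$\big(\operatorname{avg}_D|S-1|^i\big)^{1/i}\lessapprox\eta\quad\text{on every disc }D\text{ of radius at least }\epsilon^2.\tag{5.5}$$

If $G$ belongs to the fixed path, the bound on $\mathsf m$ is trivial. Taking $\Xi'=G^{-1}\Xi G$ gives $\tilde\alpha=GSe_1$, and Step 4 applies with $p=0$. In Steps 2 and 3 we assume $G=G_\tau$.

**Step 2: Laurent expansion.** Let $S_{\rm out}$ correspond to $\Xi$, and let $S_{\rm in}$ correspond to $1_{D_4}k_\tau^{-1}\Xi k_\tau$. Then $v=S_{\rm in}^{-1}k_\tau^{-1}\tilde\alpha$ is holomorphic on $D_4$. Likewise $w=S_{\rm out}^{-1}\tilde\alpha$ is holomorphic on $|z|>1$, with $w(\infty)=e_1$.

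The matrix $S_{\rm out}^{-1}k_\tau S_{\rm in}$ is holomorphic on $1<|z|<4$. By (5.5), it differs from $k_\tau$ by $\lessapprox\eta$ on $\frac32\le|z|\le3$. Thus $w=k_\tau v+q$, where $q$ is holomorphic on the annulus. With $\mathsf n=\|v\|_{L^2(|z|=3)}$, the $L^2$-norms of $q$ on the circles $|z|=\frac32$ and $|z|=3$ are $\lessapprox\eta\mathsf n$.

Split $q=q^++q^-$ into nonnegative and negative powers of $z$, and put $p=-v_1(0)$. Comparing coefficients in $w_1=v_1/z+q_1$ and $w_2=\tau v_1+zv_2+q_2$ gives $\tau p=q_2^+(0)$ and
$$v_1=z-p-zq_1^+,\qquad v_2=-\tau(1-q_1^+)-\frac{q_2^+-q_2^+(0)}z,\qquad w=\Big(1-\frac pz,\,0\Big)+q^-.$$
It follows that $\mathsf n\lesssim1+|p|$ and
$$\begin{aligned}|\tau p|+|v-(z-p,-\tau)|&\lessapprox\eta(1+|p|)&&\text{on }D_2,\\|w-(1-p/z,0)|&\lessapprox\eta(1+|p|)/|z|&&\text{for }|z|\ge2.\end{aligned}\tag{5.6}$$

**Step 3: the bound on $\mathsf m$.** Put $\bar\eta=\eta+|\tau|$. On $D_2$, (5.1) gives $m\lesssim|S_{\rm in}-1|+|\tau|+|v_2|/|v|$. Outside $D_2$ the same holds with $S_{\rm out}$ and $w$. By (5.6),
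$$m\lessapprox|S-1|+|\tau|+\min\Big\{1,\frac{\bar\eta(1+|p|)}{|z-p|}\Big\}.$$
Integrate the fourth power against $\nu$. The first two terms contribute $\lessapprox\bar\eta^4$, by (5.5) on dyadic discs. The last term contributes $\lesssim\bar\eta^2$ on $\{|z-p|\le(1+|p|)/2\}$, and $\lessapprox\bar\eta^4$ elsewhere. Hence $\mathsf m\lessapprox\bar\eta$.

**Step 4: the case $\eta\le\epsilon^{1+\gamma/8}$.** Now (5.6) gives $|p|\lessapprox\eta/|\tau|$. By Rouché's theorem $v_1$ has a zero within $\lessapprox\eta$ of $p$, and we replace $p$ by this zero.

By (5.6), $\tilde\alpha=\tilde S\Psi'$ with $|\Psi'-\Psi_{G,p}|\lessapprox(\eta/|\tau|)|\Psi_{G,p}|$. Here $\tilde S$ has determinant $1$ and satisfies (5.5). Therefore
$$\operatorname{dist}(\alpha,[\Psi_{G,p}])+\big|\log|\tilde\alpha|-\log|\Psi_{G,p}|\big|\lessapprox\eta/|\tau|+|\tilde S-1|.$$
This proves (1).

The form $a=\langle d\tilde\alpha,\tilde\alpha\rangle/|\tilde\alpha|^2$, defined by the Hermitian product, satisfies $\alpha^*\omega=\frac12d\operatorname{Im}a$, $\operatorname{Re}a=d\log|\tilde\alpha|$ and $|a^{0,1}|\lesssim|b_G|+|\Xi|$. Hence
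$$\int\phi\,\alpha^*\omega=\frac12\int\Delta\phi\,\log|\tilde\alpha|+O(s+\eta).$$
The same formula holds for $\Psi_{G,p}$, and (2) follows.

On $D_{\epsilon^2}(p)$ we have $|v_1|\lesssim\epsilon^2$ and $|v_2|\gtrsim\epsilon$. Thus $|\hat\alpha_1|\lesssim\epsilon+|S_{\rm in}-1|$, which proves (3). ∎

## 6 Solutions with a twisted tube

This section proves Theorem B.

### 6.1 The Hamiltonian

Choose smooth functions as follows.

- $\varsigma:\mathbb R\to[0,1]$ equals $1$ for $|t|\le1/\epsilon$, vanishes for $|t|\ge L$, and satisfies $|\varsigma'|\le2/L$.
- $\tau(t)=\epsilon\exp(2\pi i\vartheta(t/\ell))$, where $\vartheta$ is a fixed function with $\vartheta=0$ on $(-\infty,0]$, $\vartheta=1$ on $[1,\infty)$ and $\vartheta'>0$ in between.
- $\zeta:[1,\infty)\to[0,1]$ equals $1$ for $\rho\le\epsilon^{-20}$, vanishes for $\rho\ge\rho_1(\epsilon)$, and satisfies $|\rho\zeta'|\le\epsilon^{50}$.

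Define
$$H_0=\operatorname{Re}\big\langle b_{G^{\varsigma(t)\zeta(\rho)}}+\zeta(\rho)(\tau(t)-\epsilon)\beta,\ \mu\big\rangle,$$
extended by zero. It is supported in $[-L,L]\times\bar D_1\times\{\rho\le\rho_1\}$, and $|\nabla H_0|\lesssim\rho$.

Let $G(t)=G_{\tau(t)}$ for $t\in[0,\ell]$, and $G(t)=G^{\varsigma(t)}$ otherwise. Where $\zeta=1$ we have $H_0=\operatorname{Re}\langle b_{G(t)},\mu\rangle$.

Put $\delta=\epsilon^{400}$, and let $\varrho=\varrho_*$ be a large universal multiple of $\sqrt L\rho_1$. Let $f$ be a $\delta$-solution. We show that $f$ is homotopic to (1.3) once $\epsilon$ is small.

We use the following energy inequality. If $f$ takes values in $Y_\varrho$ and $b:\mathbb R^3\to\mathfrak{sl}_2(\mathbb C)$ is supported in $[-L,L]\times\bar D_1$, then
$$\int_M|\partial_tf|^2+4|\bar\partial f-b\cdot f|^2\le\big\|\mathcal Ff-\nabla\operatorname{Re}\langle b,\mu\rangle\big\|_{L^2}^2+2\Big|\int_M\langle\partial_tb,\mu\rangle\Big|.\tag{6.1}$$
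To see this, expand $|I_1\partial_tf+2I_2(\bar\partial f-b\cdot f)|^2$ using (4.2) and (5.2). The term containing $f^*\Omega$ integrates to zero because $f$ is null-homologous. The other cross term is $2\operatorname{Im}\langle b,\partial_t\mu\rangle$, which we integrate by parts.

### 6.2 The size of a solution

**Lemma 6.1.** *The map $f$ takes values in $Y_{\varrho/2}$, and $\rho\circ f\lessapprox1$. Outside $B_{R/2}(0)$ it lies within $\epsilon^{90}$ of $y_0$. Moreover, with $\xi=\bar\partial f-b_{G(t)}\cdot f$,*
$$\mathcal E:=\epsilon^{2.9}+\int_M|\partial_tf|^2+|\xi|^2\lessapprox\epsilon^{1+\gamma}.$$

*Proof.* **Step 1: confinement.** By (1.2), the energy $E=\int|df|^2$ is $\lesssim L\rho_1^2$. Summing the Poincaré inequality over dyadic balls gives
$$\operatorname{avg}_{B_s(x)}\operatorname{dist}(f,y_0)\lesssim\sqrt{E/s}+\delta\qquad(s\le r_0).$$
Proposition 4.1 on unit balls shows that $f(M)\subset Y_{\varrho/2}$. Put
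$$K=\max\rho\circ f,\qquad N(t)=\|\rho\circ f(t,\cdot)\|_{L^2(D_1)},\qquad N=\max_{|t|\le L}N(t).$$
Proposition 4.1 on balls of radius $s\le1$ gives $K\lesssim1+\sqrt{E/s}+sK$. Choosing $s$ small and fixed, we obtain
$$K^2\lesssim1+E\lesssim LN^2.\tag{6.2}$$
Since $E\lesssim LK^2$, the same proposition on balls of radius $R/4$ gives
$$\operatorname{dist}(f,y_0)\lesssim\epsilon^{100}K\quad\text{outside }B_{R/2}(0).\tag{6.3}$$

**Step 2: a polynomial bound.** Put $G'(t)=G^{\varsigma(t)\zeta(K)}$ and $b'=b_{G'(t)}$. Let $\mathcal E'$ be the left side of (6.1) for $b'$, and let $\eta'(t)^2$ be the integral of its integrand over $\{t\}\times D_{2R}$.

For $\rho\le K$ we have $\rho|\zeta(\rho)-\zeta(K)|\le\epsilon^{50}K$. So the first term on the right of (6.1) is $\lesssim\epsilon^2\ell N^2+\epsilon^{90}K^2$. By (6.3) and Proposition 5.1,
$$\|\mu-\mu_{G'(t)}\|_{L^1(D_1)}\lessapprox\epsilon^{98}K^2+\epsilon^{-2}(\eta'+\eta'^2).\tag{6.4}$$
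Using (5.3) and $|\partial_tb'|\lesssim1/L$, we get
$$\Big|\int\langle\partial_tb',\mu\rangle\Big|\lessapprox\epsilon^{98}K^2+\epsilon^3\sqrt{\mathcal E'}+\epsilon^8\mathcal E'.\tag{6.5}$$
Hence
$$\mathcal E'\lessapprox\epsilon^{1+\gamma}N^2+\epsilon^5+\epsilon^{90}K^2.\tag{6.6}$$

Every $t\in[-L,L]$ is within $1/\epsilon$ of a time $t'$ with $\eta'(t')^2\le\epsilon\mathcal E'$. For this time, $|N(t)-N(t')|\lesssim\sqrt{\mathcal E'/\epsilon}$. By (6.4) and (6.6),
$$N^2\lessapprox\epsilon^{-2}+\mathcal E'/\epsilon+\epsilon^{98}K^2\lessapprox\epsilon^{-2}+\epsilon^\gamma N^2+\epsilon^{89}K^2.$$
Together with (6.2), this gives $N\lessapprox\epsilon^{-1}$, $K\lessapprox\epsilon^{-6}$ and $\mathcal E'\lessapprox\epsilon^{\gamma-1}$. In particular, $\zeta=1$ on the image of $f$, and (6.3) gives the asserted bound outside $B_{R/2}(0)$.

**Step 3: the sharp bound.** For $|t|\le R$, cut off $f(t,\cdot)$ to $y_0$ on the annulus $R\le|z|\le2R$, using a holomorphic chart. This adds $O(\epsilon^{90})$ to the $L^2$-error. The resulting slices are framed, because they depend continuously on $t$ and the one at $t=R$ stays near $y_0$.

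At the times $t'$ above, $\eta'(t')\lessapprox\epsilon^{\gamma/2}$, so (5.4) applies. It gives
$$N^2\lessapprox1+\mathcal E'/\epsilon\lessapprox1+\epsilon^\gamma N^2.$$
Thus $N\lessapprox1$ and $\mathcal E'\lessapprox\epsilon^{1+\gamma}$. Since $b_{G(t)}-b'=(\tau(t)-\epsilon)\beta$, the bound on $\mathcal E$ follows.

A null-homotopic sphere $u$ satisfies $\int|du|^2=4\int|\bar\partial u|^2$. Applied to the framed slices, this gives
$$\int_{\{t\}\times D_R}|df|^2\lessapprox1+\eta'(t)^2.\tag{6.7}$$
Hence $s^{-1}\int_{B_s(x)}|df|^2\lessapprox1$ for $x\in B_{R/2}(0)$ and $1\le s\le R/2$. Summing over the $O(\log R)$ dyadic scales gives $\operatorname{avg}_{B_1(x)}\operatorname{dist}(f,y_0)\lessapprox1$. Proposition 4.1, applied as in Step 1, now yields $K\lessapprox1$. ∎

### 6.3 Improving the energy estimate

From now on we use the framed slices of Step 3 with $G=G(t)$. Put
$$\eta(t)=\epsilon^{50}+\Big(\int_{\{t\}\times D_{2R}}|\partial_tf|^2+|\xi|^2\Big)^{1/2}.$$
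Then $\int\eta^2\,dt\lesssim\mathcal E$ over any interval of length at most $2L$. Call $t$ **good** if $\eta(t)\le\epsilon^{1+\gamma/8}$. For good $t$, let $p_t$ be the point provided by Proposition 5.2.

We record two consequences of Lemma 6.1. First, let $\phi$ be a bump of radius $s$ supported in $D_R$, and put $F_t(\phi)=\int\phi\,\alpha(t,\cdot)^*\omega$. Since $\omega$ is closed, (6.7) gives $|\partial_tF_t(\phi)|\lessapprox s^{-1}\eta(1+\eta)$. Hence, for $|t-t'|\le2L$,
$$|F_t(\phi)-F_{t'}(\phi)|\lessapprox s^{-1}\big(\sqrt{|t-t'|\mathcal E}+\mathcal E\big).\tag{6.8}$$

Second, $|\mu|\lessapprox1$ and $|\bar\partial\mu|\lessapprox1+|\xi|$. On a disc of radius $\sqrt s$, split $\mu$ into a Cauchy transform and a holomorphic function. This gives $\int_{D_s(z)}|\nabla\mu|^2\lessapprox\eta^2+s$. Therefore, for $s\le\frac14$ and $(t,z)\in B_{R/2}(0)$,
$$s^{-1}\int_{[t-s,t+s]\times D_s(z)}|d\mu|^2\lessapprox\mathcal E/s+s.\tag{6.9}$$

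**Lemma 6.2.** $\mathcal E\lessapprox\epsilon^{2.9}$.

*Proof.* **Step 1: reduction to one holomorphic function.** In this proof $|t|\le1/\epsilon$, so that $G(t)=G_{\tau(t)}$. Let $\mu_{11}$ and $\mu_{22}$ denote the coefficients of $e_1^2$ and $e_2^2$. Put
$$U=(k^{-1}\mu)_{11}=(k_\tau^{-1}\mu)_{11},\qquad P_t=-\mathcal C\big(U(t,\cdot)\,\bar\partial\chi\big).$$
The function $P_t$ is holomorphic on $D_{1/2}$, and it equals $z^2$ there if $\mu=\mu_G$. Moreover,
$$\int_{\mathbb C}\langle\beta,\mu\rangle=c_0\pi P_t(0).$$

On $D_{1/2}$ we have $\mu_{11}-P_t=\mathcal C((1-\chi)\bar\partial U)$. Also $|\bar\partial U|\lessapprox|\xi|$ on $D_1$. For discs $D\subset D_{1/2}$ of radius at least $\epsilon^2$, it follows that
$$\operatorname{avg}_D|\mu_{11}-P_t|\lessapprox\eta(t).\tag{6.10}$$
Directly from the definition,
$$\|P_t-P_{t'}\|_{C^2(D_{1/4})}\lessapprox\sqrt{|t-t'|\mathcal E}.\tag{6.11}$$

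Apply (6.1) to $b_{G(t)}$. The times outside $[0,\ell]$ are estimated as in (6.5). Since $\int\tau'dt=0$ and $|\tau'|\lesssim\epsilon/\ell$, we obtain, for every constant $c$,
$$\mathcal E\lessapprox\epsilon^{2.9}+\frac\epsilon\ell\int_0^\ell|P_t(0)-c|\,dt.\tag{6.12}$$

**Step 2: the bubble hardly moves.** On $D_{1/2}$,
$$[\Psi_{G,p}]^*\omega=\frac{\epsilon^2}{(|z-p|^2+\epsilon^2)^2}\,d\mathrm{area}.$$
Let $t$ be good, and let $\phi$ be a bump of radius $s$ with $\epsilon^{0.99}\le s\le\epsilon^{\gamma/16}$. By Proposition 5.2(2), $F_t(\phi)=\pi+o(1)$ if $\phi$ is centred at $p_t$. Similarly, $F_t(\phi)=o(1)$ if its centre lies in $D_{1/4}$ at distance at least $3s$ from $p_t$. By (6.8), good times therefore satisfy
$$|p_t-p_{t'}|\lessapprox\epsilon^{0.99}+\sqrt{|t-t'|\mathcal E}.\tag{6.13}$$

Put $a=\sqrt{\mathcal E/\epsilon}$ and $r=\epsilon^{\gamma/8}a$. Then $\epsilon^{0.95}\le a\lessapprox\epsilon^{\gamma/2}$ and $\epsilon ar=\epsilon^{\gamma/8}\mathcal E$.

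Some $t_*\in[-1/\epsilon,0]$ has $\eta(t_*)\lesssim\sqrt{\epsilon\mathcal E}=\epsilon a$, and this time is good. Apply Proposition 5.2 at $t_*$, and then (6.11) and (6.13). This gives
$$\|P_t-z^2\|_{C^2(D_{1/4})}\lessapprox a\ \text{ for all }t,\qquad|p_t|\lessapprox a\ \text{ for good }t.$$
In particular, $|\partial_zP_t|\lessapprox a+|z|$ on $D_{1/4}$.

The bad times have measure $\lesssim\epsilon^{-2-\gamma/4}\mathcal E\lessapprox\epsilon^{3\gamma/4-1}$. So there is a good $t_0\in[-\epsilon^{\gamma/2-1},0]$. Write $p_*=p_{t_0}$. For $t\in[0,\ell]$ we have $\sqrt{|t-t_0|\mathcal E}\lesssim\epsilon^{\gamma/8}r$.

Take $c=P_{t_0}(0)-P_{t_0}(p_*)$. By (6.11), $|P_t(0)-c|\lessapprox|P_t(p_*)|+ar$. The term $\epsilon ar$ can be absorbed in (6.12), so
$$\mathcal E\lessapprox\epsilon^{2.9}+\frac\epsilon\ell\int_0^\ell|P_t(p_*)|\,dt.\tag{6.14}$$
Let $\phi_*$ be a bump of radius $r$ centred at $p_*$. By (6.8),
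$$F_t(\phi_*)=\pi+o(1)\qquad\text{for all }t\in[0,\ell].\tag{6.15}$$

**Step 3: the bubble stays attached.** Let $t\in[0,\ell]$ with $\eta(t)\le1$. We claim that $|P_t|<\epsilon^{2\gamma}$ somewhere on $D_{2r}(p_*)$.

Suppose not. Fix $z_0$ in this disc, put $s=\epsilon^{1/2}$, and let $Z=[t-s,t+s]\times D_s(z_0)$. By (6.9), $\mu$ differs from its mean on $Z$ by $\lessapprox\epsilon^{1/4}$ in $L^2$-mean. By (6.10) and (6.11),
$$\big|\operatorname{avg}_Z\mu_{11}-P_t(z_0)\big|\lessapprox\epsilon^{1/4}.$$

On $D_{1/2}$, (5.1) gives $\mu_{22}=(A\mu)_{11}$. By Proposition 5.1, each slice satisfies $\|\mu_{22}\|_{L^1(D_{1/2})}\lessapprox\epsilon^2+\eta+\eta^2$. Cauchy's formula gives the same bound for the mean of $|\mu_{22}|$ on $D_s(z_0)$. Averaging in time yields $\operatorname{avg}_Z|\mu_{22}|\lessapprox\epsilon^{1/4}$.

Choose a value $y$ of $f$ with $|\mu(y)-\operatorname{avg}_Z\mu|\lessapprox\epsilon^{1/4}$. Proposition 4.2 applies on $B_s(t,z_0)$ with $d=\epsilon^{3\gamma}$, because $W\le\epsilon^{1/5}\le d^n$. It shows that, at $(t,z_0)$,
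$$|\mu_{11}|\ge\tfrac12\epsilon^{2\gamma},\qquad|\mu_{22}|\le2\epsilon^{1/10}.$$
So $\alpha(t,\cdot)$ lies within $O(\epsilon^{0.04})$ of $[e_1]$ on all of $D_{2r}(p_*)$. Near $[e_1]$ the form $\omega$ has a primitive vanishing at $[e_1]$. Stokes' theorem and (6.7) give $|F_t(\phi_*)|\lessapprox\epsilon^{0.04}$, contradicting (6.15). This proves the claim.

It follows that $|P_t(p_*)|\lessapprox\epsilon^{2\gamma}+ar$ whenever $\eta(t)\le1$. The remaining times have measure $\lesssim\mathcal E$, so (6.11) extends this bound to all of $[0,\ell]$. Now (6.14) gives
$$\mathcal E\lessapprox\epsilon^{1+2\gamma}.$$

**Step 4: conclusion.** Let $\mathsf b$ be the measure of the bad times in $[0,\ell]$. We now know that
$$\mathsf b\lesssim\epsilon^{-2-\gamma/4}\mathcal E\lessapprox\epsilon^{3\gamma/4}\ell.$$
For good $t\in[0,\ell]$, Proposition 5.2(3) and (6.10) give $|P_t(p_t)|\lessapprox\eta(t)+\epsilon^2$. Also $|p_t-p_*|\lessapprox r$ by (6.13). Thus
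$$|P_t(p_*)|\lessapprox\eta(t)+\epsilon^2+ar.$$
Each bad time is within $2\mathsf b$ of a good time in $[0,\ell]$. For bad $t$, (6.11) therefore gives
$$|P_t(p_*)|\lessapprox\epsilon^{1+\gamma/8}+ar+\sqrt{\mathsf b\mathcal E}.$$
Substituting both bounds in (6.14) yields
$$\mathcal E\lessapprox\epsilon^{2.9}+\epsilon\sqrt{\mathcal E/\ell}+\big(\epsilon^{\gamma/8}+\epsilon^{-\gamma/8}\ell^{-1}+\epsilon^{5\gamma/8}\big)\mathcal E.$$
Since $\epsilon^2/\ell=\epsilon^{3-\gamma}\le\epsilon^{2.9}$, the lemma follows. ∎

### 6.4 Proof of Theorem B

Call $t$ **very good** if $\eta(t)\le\epsilon^{1.1}$. By Lemma 6.2, the other times have measure $\lessapprox\epsilon^{0.7}$. Fix $x=(t,z)\in B_{R/2}(0)$ and a very good $t'$ with $|t-t'|\le\epsilon^{0.69}$. Put $s=\epsilon^{1.02}$.

The model $[\Psi_{G(t'),p_{t'}}]$ has gradient $\lesssim1/\epsilon$. Let $\phi$ be a bump of radius $s$ centred at $z$. Proposition 5.2(2) and (6.8) give $|F_{t''}(\phi)|\lessapprox\epsilon^{0.04}$ for all $|t''-t|\le s$. On each slice,
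$$|\nabla\alpha|^2\,d\mathrm{area}=2\alpha^*\omega+4|\bar\partial\alpha|^2\,d\mathrm{area}.$$
Combining this with (6.9) and (4.1), we obtain
$$s^{-1}\int_{B_s(x)}|df|^2\lessapprox\epsilon^{0.04}.$$
By Proposition 4.1, $f$ oscillates by $\lessapprox\epsilon^{0.02}$ on $B_{s/2}(x)$.

The $L^2$-distance between $\alpha(t,\cdot)$ and $\alpha(t',\cdot)$ on $D_s(z)$ is $\lesssim\sqrt{|t-t'|\mathcal E}\le\epsilon^{1.7}$. Proposition 5.2(1) now gives the pointwise estimate
$$\operatorname{dist}\big(\alpha(t,z),[\Psi_{G(t'),p_{t'}}(z)]\big)\lessapprox\epsilon^{0.02}.\tag{6.16}$$

We assemble these models into a continuous map. In this paragraph $\tau$ is the parameter of $G(t)$. For $|p|,|p'|\le\frac14$, the models $[\Psi_{G,p}]$ and $[\Psi_{G,p'}]$ are uniformly $o(1)$-close if $|p-p'|=o(|\tau|)$. For $G=G_\tau$ the converse holds too, by evaluation at $z=p$. Changing $t$ by $\epsilon^{0.69}$ changes the model by $o(1)$. Where $|\tau|\ge\epsilon^{0.01}$, we have $|p_{t'}|=o(|\tau|)$ and may replace $p_{t'}$ by $0$.

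Choose very good times with gaps at most $\epsilon^{0.69}$, and interpolate their points linearly to obtain a continuous, compactly supported function $p(t)$. By (6.16), consecutive points differ by $o(|\tau|)$. Let $\phi$ be a bump of radius $1$ centred at $0$. Then $\alpha\circ f$ is uniformly $o(1)$-close, on all of $M$, to
$$\Big[G(t,z)\binom1{-\tau\,p(t)\phi(z)}\Big],$$
extended by $[e_1]$. Here we also use Lemma 6.1 outside $B_{R/2}(0)$.

The region $Y_\varrho$ deformation retracts onto $\Sigma$. Scaling $p(t)$ to zero shows that $f$ is homotopic to $[\Psi]$, where
$$\Psi=G(t,z)e_1:\mathbb R^3\to\mathbb C^2\setminus\{0\}$$
equals $e_1$ outside a compact set.

It remains to compute the degree of $\Psi$. For $t\in[0,\ell]$,
$$\Psi=k(z)\binom z{\tau(t)(\chi(z)-1)}.$$
Replace $\tau(t)$ by $\epsilon+\sigma(\tau(t)-\epsilon)$, with $\sigma\in[0,1]$. At $\sigma=0$ we obtain $G^{\varsigma(t)}e_1$, which has degree zero because $\varsigma$ can be scaled to $0$. The resulting homotopy of maps to $\mathbb C^2$ has exactly one zero, at $z=0$, $\sigma=\frac12$, $\tau(t)=-\epsilon$. This zero is nondegenerate. Hence $\Psi/|\Psi|$ has degree $\pm1$, and $[\Psi]$ is a map of the form (1.3).

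Fixing $\epsilon$ sufficiently small determines $\varrho_*$, $H_0$ and $\delta$, and completes the proof. ∎

## References

- **[AB26]** L. Asselle and R. Brilleslijper, *Towards a higher dimensional Hamiltonian Floer theory I: analytical foundations and compactness*, arXiv:2603.01832.
- **[BT19]** C. Bellettini and G. Tian, *Compactness results for triholomorphic maps*, J. Eur. Math. Soc. 21 (2019).
- **[CF90]** F. Chiarenza and M. Frasca, *A remark on a paper by C. Fefferman*, Proc. Amer. Math. Soc. 108 (1990), 407–409.
- **[CWY99]** S.-Y. A. Chang, L. Wang and P. C. Yang, *Regularity of harmonic maps*, Comm. Pure Appl. Math. 52 (1999).
- **[Doa19]** A. Doan, *Seiberg–Witten monopoles with multiple spinors on a surface times a circle*, J. Topol. 12 (2019).
- **[Don12]** S. K. Donaldson, *Calabi–Yau metrics on Kummer surfaces as a model glueing problem*, arXiv:1007.4218.
- **[Esf23]** S. Habibi Esfahani, *Towards a monopole Fueter Floer homology I: a compactness theorem*, arXiv:2305.09456.
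- **[GH12]** V. L. Ginzburg and D. Hein, *Hyperkähler Arnold conjecture and its generalizations*, Internat. J. Math. 23 (2012).
- **[HNS09]** S. Hohloch, G. Noetzel and D. Salamon, *Hypercontact structures and Floer homology*, Geom. Topol. 13 (2009).
- **[Lye22]** J. O. Lye, *Geodesics on a K3 surface near the orbifold limit*, arXiv:2209.04814.
- **[Rze26]** J. Rzemieniecki, *On bubbling of Fueter maps*, arXiv:2608.26803.
- **[Sal13]** D. Salamon, *The three-dimensional Fueter equation and divergence-free frames*, arXiv:1202.4165.
- **[Wal17]** T. Walpuski, *A compactness theorem for Fueter sections*, Comment. Math. Helv. 92 (2017).
- **[Wil26]** B. Wilson, *Existence of multi-monopoles on mapping tori*, arXiv:2605.22574.
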